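\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\def\zz{{\bf Z}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\co{\colon\thinspace}
\def\calc{\mathcal{C}}
\def\calh{\mathcal{H}}
\def\calr{\mathcal{R}}
\def\cale{\mathcal{E}}
\def\cs{\mathop{\#}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Zero surgery and the stable topological 4--genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many knots in $S^3$ that have the same $0$--surgery and are linearly independent in the topological concordance group. In fact, the stable 4--genus is a norm on their span. Thus the conjecture of Akbulut and Kirby fails in the topological category. The obstruction is a real number attached to each simple root of the Alexander polynomial on the unit circle. Its invariance follows from a bound on the genus of locally flat surfaces, proved using flat $SU(2)$ connections on a finite complex. A final example is a winding number one pattern that takes the unknot to a ribbon knot but does not act as the identity on topological concordance.
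\end{abstract}

\maketitle

\section{Summary.}

In this paper surfaces in $B^4$ are locally flat, $g_4$ is the topological 4--genus, and $\calc$ is the topological concordance group. Akbulut and Kirby conjectured that knots with homeomorphic $0$--surgeries are concordant~\cite[Problem 1.19]{kirby}. Since a knot need not be concordant to its reverse~\cite{liv83}, this is understood up to orientation. The smooth conjecture was disproved by Yasui~\cite{yas}, and Miller and Piccirillo~\cite{mp} gave counterexamples with diffeomorphic $0$--traces. Their invariants do not obstruct locally flat concordances.

To our knowledge the topological conjecture has remained open. The difficulty is that the standard obstructions, namely the Blanchfield form, Casson-Gordon invariants and von Neumann signatures, are all computed from the $0$--surgery. The closest results we know concern knots whose $0$--surgeries are rationally homology cobordant~\cite{cfhh} and links whose $0$--surgeries are homology cobordant~\cite{cp}. We disprove the conjecture in a form that uses Livingston's stable 4--genus~\cite{liv}, $g_{st}(K)=\lim_{n\to\infty} g_4(nK)/n$.

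\begin{theorem}\label{mainthm}
There is an infinite set of knots in $S^3$, all with the same oriented $0$--surgery, such that $g_{st}(J)>0$ for every nontrivial integer linear combination $J$ of them. In particular, they are linearly independent in $\calc$. No two of them are topologically concordant, however they are oriented.
\end{theorem}

The knots are annulus twists of a single knot. They are distinguished by a real number $a_\omega(K)$, the {\it slope} of $K$ at a simple root $\omega$ of its Alexander polynomial. Corollary~\ref{invariance} shows that the slope is a topological concordance invariant. The same methods give a winding number one pattern $P$ which takes the unknot to a ribbon knot and satisfies $P(J)\ne J\in\calc$ for some $J$ (Theorem~\ref{satthm}). We know of no earlier example of this.

The strategy for bounding $g_{st}$ comes from~\cite{liv}. There, a surface of small genus bounded by $nK$ forces a large space of characters to have small Casson-Gordon signatures, and one finds a character in that space which is spread over many summands. Here twisted cohomology classes take the place of the characters, and a quartic function takes the place of the signature. Theorem~\ref{bound} plays the role of Gilmer's inequality.

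The proof of Theorem~\ref{bound} adapts the argument by which Donaldson~\cite{don} and Fintushel and Stern~\cite{fs} rule out a moduli space with just one reducible point. We use only connections that are nearly flat. The moduli space can then be built from the homotopy type of the surface exterior, with no smooth structure. The device of keeping only half of the obstruction space is due to Borisov and Joyce~\cite{bj}, and Lemma~\ref{arc} is a version with boundary of the isotropy of the normal cone in Oh and Thomas~\cite{ot}. For smooth surfaces, genus and clasp number bounds from Chern-Simons values on connected sums were developed by Daemi and Scaduto~\cite{ds}; see also Imori~\cite{im}. That work suggested the form of Theorem~\ref{stable}. No result from gauge theory is used.

\section{Algebraic preliminaries.}

The function $g_{st}$ is a seminorm on the rationalized concordance group; the proof in~\cite{liv} applies in either category. For a Seifert matrix $V$ of $K$ and a unit complex number $\omega\neq 1$, let $\sigma_\omega(K)$ and $\eta_\omega(K)$ be the signature and nullity of $(1-\omega)V+(1-\bar\omega)V^{T}$. No averaging is done at roots of the Alexander polynomial $\Delta_K$. We use the following standard facts, for which see~\cite{con}.

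Both $\sigma_\omega$ and $\eta_\omega$ are additive. The polynomial $\Delta_K$ and the signature function depend only on the oriented $0$--surgery. At a simple root of $\Delta_K$ the signature function jumps by $\pm2$, and its value is the average of its one-sided limits. If $\Delta_K(\omega)\ne0$, then $|\sigma_\omega(K)|\le 2g_4(K)$ by~\cite{pow}, and hence $|\sigma_\omega(K)|\le 2g_{st}(K)$.

Call a map $\varphi$ between complex vector spaces {\it homogeneous} if it is continuous and $\varphi(cw)=c\varphi(w)$ for all $c\in\cc$. The first lemma replaces the fact, used in~\cite{liv}, that a subspace of large dimension contains a vector with many nonzero coordinates.

\begin{lemma}\label{spread}
For $0\le r<N$ there is a homogeneous map $\psi\co\cc^N\to\cc^r$ such that $\psi(w)=0$ implies
$$\sum |w_i|^4\le \frac{1}{r+1}\Big(\sum|w_i|^2\Big)^2.$$
\end{lemma}

\begin{proof}
Let $m$ be the $(r+1)$--st largest of the numbers $|w_i|$. Let $w_i'$ have the same argument as $w_i$ and modulus $\max(0,|w_i|-m)$. At most $r$ of the $w_i'$ are nonzero. Choose $e_1,\dots,e_N\in\cc^r$, any $r$ of which are independent, and put $\psi(w)=\sum w_i'e_i$. If $\psi(w)=0$, then every $w_i'$ is zero, so $|w_i|\le m$ for all $i$. Hence $\sum|w_i|^4\le m^2\sum|w_i|^2$, while $(r+1)m^2\le\sum|w_i|^2$.
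\end{proof}

\begin{lemma}\label{forms}
Let $d\co C\to C'$ be a linear map of finite dimensional Euclidean spaces, and let $Q$ be a quadratic form on $C$ whose restriction to $\ker d$ has positive index $b$. The positive index of $Q(c)+\kappa|dc|^2$ is at most $\rank d+b$, with equality for all large $\kappa$.
\end{lemma}

\begin{proof}
The form is nonpositive on a subspace of $\ker d$ having codimension $\rank d+b$ in $C$. For large $\kappa$ it is positive definite on the sum of a complement of $\ker d$ and a maximal positive subspace of $\ker d$.
\end{proof}

The last lemma is a standard fact about circle actions. A proof is in the appendix.

\begin{lemma}\label{circle}
Let the circle act smoothly on a manifold $Y$, freely away from the fixed set. Let $s$ be a smooth equivariant section of an equivariant vector bundle $\cale$, and let $\Omega\subset Y$ be a compact invariant set with $s\ne0$ on its frontier. Suppose that $\Omega$ contains exactly one fixed point $x$ with $s(x)=0$. Suppose also that
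$$T_xY=T^0\oplus\cc^{a},\qquad \cale_x=\cale^0\oplus\cc^{b},$$
where the circle acts trivially on the first summands and by scalar multiplication on the second. If the derivative of $s$ maps $T^0$ isomorphically onto $\cale^0$, then $a\le b$.
\end{lemma}

\section{The slope of a root.}\label{secslope}

Fix $\omega=e^{2iu}$ with $0<u<\pi$. Let $K$ be an oriented knot with tubular neighborhood $N$ and exterior $E$. Choose a real 1--form $\alpha$ on $S^3$ which is closed on $E$ and satisfies $\oint_c\alpha=\lk(c,K)$ for loops $c$ in $E$. The operator $d_\omega\zeta=d\zeta+2iu\,\alpha\wedge\zeta$ on complex forms computes cohomology with coefficients in a flat line bundle $\cc_\omega$ over $E$. This bundle is acyclic on $\partial E$. Hence
$$\calh(K)=H^1(E;\cc_\omega)$$
can be computed with forms supported in the interior of $E$, and we always use such forms.

For a $d_\omega$--closed 1--form $\zeta$, the real 2--form $\beta=-i\,\zeta\wedge\bar\zeta$ is closed. Choose a real 1--form $y$ on $S^3$ with $dy=\beta$, and set
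$$v(\zeta)=\int_{S^3}\alpha\wedge\beta=\oint_K y,\qquad q(\zeta)=\int_{S^3}y\wedge\beta.$$
Thus $q$ is the helicity of $\beta$, a twisted relative of the Sato-Levine invariant. We have $v(c\zeta)=|c|^2v(\zeta)$ and $q(c\zeta)=|c|^4q(\zeta)$. A different choice of $\alpha$ multiplies $\zeta$ by a function of modulus one and does not change $\beta$.

Let $G$ be the unit quaternions, with Lie algebra $\rr i\oplus\cc j$. The connection
$$A_t=i(u\alpha+t^2y)+t\zeta j$$
has curvature $dA_t+A_t\wedge A_t=2it^3\,y\wedge\zeta j$ on $E$. Its holonomy therefore defines a representation of $\pi_1(E)$ modulo $t^3$. Replacing $t$ by $-t$ conjugates the holonomy by $i$. For a loop $c$ in $E$ with $\lk(c,K)=1$, we can thus define $h(\zeta,c)\in\rr$ by
$$\re\hol(c)=\cos\big(u+t^2h(\zeta,c)\big)+O(t^3).$$
This number depends only on the free homotopy class of $c$.

\begin{prop}\label{basic}\
\begin{enumerate}
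\item The numbers $v$, $q$ and $h$ depend only on the class of $\zeta$ in $\calh(K)$.
\item If $c$ is embedded, each class has a representative vanishing near $c$. For such a representative, $h(\zeta,c)=\oint_cy$.
\item $\calh(K\cs J)=\calh(K)\oplus\calh(J)$, and $v$ and $q$ are additive on this sum. Passing to $-K$ changes the signs of $v$ and $q$. Reversing $K$ changes neither.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Changing $y$ by an exact form is harmless. Let $\zeta_s=\zeta+s\,d_\omega\chi$, with $\chi$ supported in the interior of $E$. The derivative of $\beta$ with respect to $s$ is $d\xi$, where $\xi=-i(\chi\bar\zeta_s-\bar\chi\zeta_s)$. So $v$ is constant, and the derivative of $q$ is $2\int\xi\wedge\beta=0$. Modulo $t^3$, the gauge transformation $\exp(t\chi j)$ carries $A_t$ to a connection of the same shape with $\zeta_1$ in place of $\zeta$. Its term in $t^2$ is a primitive of the new $\beta$, since the connection is still flat modulo $t^3$ on $E$ and is unchanged on $N$. So $h$ is unchanged.

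(2) The bundle $\cc_\omega$ is acyclic on a solid torus around $c$, so there $\zeta=d_\omega\chi$. Cut off $\chi$ and subtract. The connection is then abelian along $c$.

(3) The splitting follows from the Mayer-Vietoris sequence, since $\cc_\omega$ is acyclic on a meridional annulus. Represent the two summands by forms supported in disjoint balls. Their primitives $y$ can be supported in the same balls, which gives additivity. For $-K$, keep $\alpha$ and $\zeta$ and reverse the orientation of $S^3$. For the reverse of $K$, replace $(\alpha,\zeta,\beta,y)$ by $(-\alpha,\bar\zeta,-\beta,-y)$.
\end{proof}

\subsection{Seifert matrices.}\label{seifert}
Let $\Sigma$ be a Seifert surface with Seifert matrix $V$, and put $D=V-V^T$. Cut $E$ along $\Sigma$. By Alexander duality, each class in the first cohomology of the result is given by linking number with a unique $\xi\in H_1(\Sigma;\cc)$. Its restrictions to the two sides of $\Sigma$ are $V\xi$ and $V^T\xi$. The Mayer-Vietoris sequence therefore identifies $\calh(K)$ with the kernel of $V-\omega^{\pm1}V^T$, where the sign of the exponent is a matter of convention. In particular, $\dim\calh(K)=\eta_\omega(K)$.

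The bundle $\cc_\omega$ is trivial on $\Sigma$. After rescaling this identification, the periods of $\zeta$ on $\Sigma$ are $D\xi=(\omega^{\pm1}-1)V^T\xi$. Since $\pm D$ is the intersection matrix of $\Sigma$,
\begin{equation}\label{vformula}
v(\zeta)=\int_\Sigma\beta=\pm\, i\,\bar\xi^{\,T}D\xi .
\end{equation}
Now $(V-\omega V^T)/(1-\omega)$ is the Hermitian matrix $\frac12(V+V^T)+\frac i2(\cot u)D$. If its determinant has a simple zero at $u$, then its kernel is a line, on which its derivative is a nonzero form. So at a simple root of $\Delta_K$ we have $\dim\calh(K)=1$ and $v\neq0$.

\begin{definition}
If $\omega$ is a simple root of $\Delta_K$, the slope of $K$ at $\omega$ is $a_\omega(K)=q(\zeta)/v(\zeta)^2$, for any nonzero $\zeta\in\calh(K)$.
\end{definition}

\noindent{\bf Note.} At a simple root, an arc of irreducible $SU(2)$ representations branches off from the abelian ones~\cite{fk}. Up to sign, $a_\omega$ is the initial rate of change of the meridional angle with respect to the longitudinal angle along this arc. This explains the name and will not be used.

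\subsection{Changing the meridian.}
Let $M$ be the $0$--surgery on $K$. The functions $v$ and $q$ behave differently when $M$ is filled in a second way.

\begin{prop}\label{surgery}
Let $c\subset E$ be a knot with $\lk(c,K)=1$. Suppose that surgery on $K$ and $c$, with framings $0$ and $f$, yields $S^3$. Let $K'$ be the core of the solid torus glued in along $c$, oriented so that its meridian is homologous to $c$ in $M$. There is an isomorphism $\calh(K)\cong\calh(K')$ under which
$$v'=v,\qquad q'=q-2v\,h(\,\cdot\,,c)+fv^2.$$
\end{prop}

\begin{proof}
Each of the two knot exteriors is obtained from $M$ by removing a solid torus on which $\cc_\omega$ is acyclic. So both spaces equal $H^1(M;\cc_\omega)$. Choose $\zeta$ vanishing near $K$ and $c$. It then serves for both knots, and $v'=\int_M\alpha\wedge\beta=v$.

Write $h=\oint_cy$, and let $\alpha_c$ be a closed form on the exterior of $c$ that measures linking number with $c$. On the link exterior put
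$$y'=y+(fv-h)\alpha-v\alpha_c.$$
This form is closed near the boundary and has period zero on both surgery slopes. So it extends to a primitive of $\beta$ on the new $S^3$. Since $\int\alpha_c\wedge\beta=h$, we obtain $q'=\int y'\wedge\beta=q+(fv-h)v-vh$.
\end{proof}

\section{A family of knots with a common $0$--surgery.}\label{secfamily}

We use Osoinach's annulus twist~\cite{os}. Let $B\subset S^3$ be an unknotted annulus whose core $\gamma$ has linking number $1$ with its parallel in $B$. Join the two boundary circles by a band $b$ so that $B\cup b$ is orientable. Let $b$ pass through the interior of $B$ exactly twice, in opposite directions, in two nearby ribbon singularities on the same side of $\gamma$. These divide $b$ into segments $b_1$, $b_2$ and $b_3$. The boundary of $B\cup b$ is a knot $K$.

Remove disks around the two singularities from $B$, and join the resulting circles by a thin tube surrounding $b_2$. This gives a genus two Seifert surface $\Sigma$. A basis for its homology consists of:
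\begin{itemize}
\item the core $\gamma$;
\item a curve $\delta$ that runs along $b$ and closes up across $B$;
\item a meridian $m$ of the tube;
\item a curve $l$ that runs along the tube parallel to $\delta$, and closes up by an arc in $B$ missing $\gamma$ and $\delta$.
\end{itemize}
Push curves off $\Sigma$ in the direction that points out of the tube. With suitable orientations of $\gamma$ and $m$, the Seifert matrix has the form on the left.
$$\begin{pmatrix}1&e+1&0&k\\ e&d&1&r\\ 0&1&0&1\\ k&r&0&s\end{pmatrix}\qquad\qquad
V=\begin{pmatrix}1&1&0&0\\ 0&0&1&0\\ 0&1&0&1\\ 0&0&0&1\end{pmatrix}$$
By winding $l$ around the tube we make $s=1$. Crossing changes between $b_2$ and $b_1$ then make $r=0$. Next, crossing changes between $b_2$ and a short piece of $B$, met by $\gamma$ but by no other basis curve, make $k=0$. The same operation on $b_1$ makes $e=0$, and full twists in $b_1$ make $d=0$. No step disturbs the entries fixed earlier. We choose $K$ in this way, so that its Seifert matrix is $V$.

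We have
$$\det(V-tV^T)=t^2-(1-t)^4=-(t^2-t+1)(t^2-3t+1).$$
For the rest of this section take $u=\pi/6$, so that $\omega=e^{i\pi/3}$ is a simple root. The kernel of $V-\omega V^T$ is spanned by $\xi=(-\omega,1,1,-\bar\omega)$. The first entry of $D\xi$ is $1$, and $\bar\xi^{\,T}D\xi=2i\sqrt3$. The vector for $\bar\omega$ is $\bar\xi$. By Section~\ref{seifert}, there is a generator $\zeta\in\calh(K)$ whose period $x$ on $\gamma$ satisfies
\begin{equation}\label{numbers}
|x|=1,\qquad |v(\zeta)|=2\sqrt3.
\end{equation}

Let $B_0\subset B$ be a slightly smaller annulus containing the two disks, with boundary $\gamma_1\cup\gamma_2$. Then $\Pi=\overline{B-B_0}\cup b$ is a pair of pants in $\Sigma$, bounded by $K$, $\gamma_1$ and $\gamma_2$.

Recall the following property of an annulus $C$ embedded in a 3--manifold. Surgery on its two boundary circles, with coefficients $1/n$ and $-1/n$ relative to the framing given by $C$, returns the same oriented manifold. The diffeomorphism is the identity away from $C$, and in a product neighborhood it rotates $C\times\{s\}$ through $\pm ns$ full turns, for $0\le s\le1$. Applied to $B_0$, this surgery carries $K$ to a knot $K_n\subset S^3$.

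In $M$, a meridian disk of the surgery torus caps off $\Pi\cap E$ to form a second annulus $\widehat\Pi$. It has the same boundary as $B_0$ and induces the same framings. Hence $M$ is also obtained by surgery on $K_n$. The slope of that surgery is $0$, since $H_1(M)$ is infinite.

\begin{theorem}\label{family}
The knots $K_n$ have the same oriented $0$--surgery, and $v$ has the same sign for all of them. The slope $a_\omega(K_n)$ is a quadratic polynomial in $n$ with positive leading coefficient.
\end{theorem}

\begin{proof}
Let $\mu\subset E$ be a small meridian of $K$, lying outside the support of $\zeta$. It meets $\widehat\Pi$ once. Surgery on $\mu\subset M$ with framing $0$ recovers $S^3$, with $K$ as the core. So $K_n$ is the core of the surgery on the framed curve $\mu_n\subset M$ obtained by twisting $\mu$ along $\widehat\Pi$.

Choose the circle fibration of $\widehat\Pi$ so that the circle $\gamma'$ through $\mu\cap\widehat\Pi$ lies in $\Pi\cap E$ and is parallel there to $\gamma_1$. Then $\mu_n$ lies in $E$ and is homotopic to $\mu(\gamma')^n$, for a suitable orientation of $\gamma'$. Proposition~\ref{surgery} gives the claim about $v$, together with
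\begin{equation}\label{slopes}
a_\omega(K_n)=a_\omega(K)+f_n-2h(\zeta,\mu_n)/v(\zeta),
\end{equation}
where $f_n$ is the framing of $\mu_n$ in $S^3$.

Take the parallel $\mu'$ of $\mu$ to cross $\widehat\Pi$ on a neighboring circle $\gamma''$. The curve $\mu_n$ is homologous to $\mu+n\gamma'$ in $\mu\cup(\gamma'\times[0,1])$. Its parallel is homologous to $\mu'+n\gamma''$ in the disjoint set $\mu'\cup(\gamma''\times[0,1])$. Since $\lk(\gamma',\gamma'')=1$, we get $f_n=n^2+cn$ for a constant $c$.

The holonomy of $A_t$ around $\mu$ is $e^{iu}$. The curve $\gamma'$ is homologous in $\Sigma$ to $\pm\gamma$, and changing the sign of $t$ conjugates its holonomy by $i$. So that holonomy is $\exp(tx'j+t^2wi+O(t^3))$, with $|x'|=|x|$ and $w$ real. Therefore
$$\re\hol(\mu_n)=\big(1-\tfrac12n^2t^2|x|^2\big)\cos u-nt^2w\sin u+O(t^3),$$
and $h(\zeta,\mu_n)=nw+\frac12n^2|x|^2\cot u$. By~\eqref{numbers} and~\eqref{slopes}, the slope is a quadratic polynomial in $n$ with leading coefficient
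$$1-\frac{|x|^2\cot u}{v(\zeta)}=1\pm\frac12.\qedhere$$
\end{proof}

\noindent{\bf Note.} Since $B$ is a Hopf band, the $K_n$ also have diffeomorphic $0$--traces, by~\cite{ajot}. As a check on the computation, suppose instead that $b$ misses the interior of $B$ and that $K$ is a trefoil. The twist then does nothing, so the leading coefficient must vanish. This agrees with the values $|x|=1$ and $|v|=\sqrt3=\cot u$ for the trefoil.

\section{A bound on the 4--genus. Flat connections.}\label{secbound}

We return to an arbitrary knot $K$ and an arbitrary $\omega\ne1$ on the unit circle.

\begin{theorem}\label{bound}
Let $\varphi\co\calh(K)\to\cc^r$ be homogeneous. Suppose that $q(\zeta)>0$ for every nonzero $\zeta$ with $\varphi(\zeta)=0$ and $v(\zeta)=0$. Then
$$2g_4(K)\ \ge\ \eta_\omega(K)-|\sigma_\omega(K)|-2r.$$
\end{theorem}

The proof occupies this section. Write $\calh=\calh(K)$ and $\eta=\eta_\omega(K)$, and give $\calh$ a Hermitian norm. By compactness of the unit sphere, there are constants $k$ and $\epsilon_0>0$ such that
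\begin{equation}\label{positive}
q(\zeta)+kv(\zeta)^2\ge\epsilon_0|\zeta|^4\quad\text{whenever }\varphi(\zeta)=0.
\end{equation}

Choose representative forms linearly in $\zeta\in\calh$, and choose the primitives $y$ linearly in $\beta$. Put
$$U=u+\tfrac k2v(\zeta),\qquad A_\zeta=i(U\alpha+y)+\zeta j.$$
On $N$ this connection is abelian, with curvature $iU\,d\alpha$. On $E$ its curvature is $o(\zeta)j$, where $o(\zeta)=2i(y+\frac k2v\alpha)\wedge\zeta$. This form is $d_\omega$--closed and cubic in $\zeta$. With the usual inner product on the quaternions,
\begin{equation}\label{boundaryterm}
\int_{S^3}\langle\zeta j\wedge o(\zeta)j\rangle=\int_{S^3}\re\big(\zeta\wedge\overline{o(\zeta)}\big)=-2q(\zeta)-kv(\zeta)^2.
\end{equation}

\subsection{A finite model.}
Let $S\subset B^4$ be a connected oriented surface of genus $g$ bounded by $K$. It has a tubular neighborhood $\nu=S\times D^2$ meeting $S^3$ in $N$~\cite[Section 9.3]{fq}. Let $X$ be its exterior and let $W=S\times S^1$, so that $\partial X=E\cup W$.

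Triangulate $\nu$ and $E$ smoothly and compatibly. The manifold $X$ has the homotopy type of a finite complex~\cite{west}. After subdividing, and using a simplicial mapping cylinder, we replace $X$ by a finite simplicial complex that contains $\partial X$ and is homotopy equivalent to $X$ relative to $\partial X$. We keep the name $X$. It still satisfies Poincar\'e-Lefschetz duality with local coefficients.

Put $L=X\cup\nu$ and $\partial L=S^3$. Order the vertices. Fix a fundamental chain $[L]=[X]+[\nu]$ whose boundary is the fundamental cycle of $S^3$. Integration makes $\alpha$ a cochain on $S^3$. Since $H^1(X;\rr)\to H^1(E;\rr)$ is an isomorphism, it extends to a real cochain $\alpha$ on $L$ that is closed on $X$.

Let $T=\{e^{is}\}\subset G$. A {\it connection} $A$ assigns to each edge $(01)$ an element $A_{01}\in G$, which must lie in $T$ if the edge is in $\nu$. An example is $\theta=\exp(iu\alpha)$. Choose a set $\Gamma$ of edges outside $\partial L$ that joins each vertex outside $\partial L$ to $\partial L$ by a unique path. Do this so that the path lies in $\nu$ whenever the vertex does.

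Let $Y$ be the set of pairs $(\zeta,A)$ in which $\zeta\in\calh$, the connection $A$ equals $\theta$ on $\Gamma$, and on each edge of $\partial L$ it is the holonomy of $A_\zeta$. Our convention is that holonomy solves $\dot g=gA_\zeta$. The space $Y$ is a product of $\calh$ with copies of $G$ and $T$, so it is a real analytic manifold.

The group $T$ acts on $Y$ by conjugation, with $e^{is}$ multiplying $\zeta$ by $e^{2is}$. The circle $T/\{\pm1\}$ acts freely away from the fixed set. That set consists of the points with $\zeta=0$ and all $A_{01}\in T$.

For a triangle $(012)$, put $H_{012}=A_{01}A_{12}A_{02}^{-1}$ and define the {\it curvature}
$$F_{012}=\log\big(H_{012}\exp(-iU\,d\alpha(012))\big).$$
We restrict $Y$ to the invariant open set where the arguments of these logarithms are near $1$. There $F$ is analytic. Let $F^\circ$ be $F$ with its values on $\partial L$ replaced by zero. The set
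$$\calr=\{\zeta=0,\ F^\circ=0\}\subset Y$$
is compact. Its only fixed point is $\theta$: at a fixed point, $A\theta^{-1}$ is a $T$--valued relative cocycle that is trivial on $\Gamma$, and $H^1(L,\partial L;T)=0$.

Let $I$ be the de Rham map from twisted forms to twisted cochains on $\partial L$. The curvature $F$ vanishes on $N$. On $E$, the usual expansions of holonomy along an edge and around a triangle give
\begin{equation}\label{expand}
A\theta^{-1}=\exp\big(I(\zeta)j+O(|\zeta|^2)\big),\qquad F=I(o(\zeta))j+O(|\zeta|^4).
\end{equation}

\subsection{Cochains and duality.}
Let $C^n$ be the space of $n$--cochains on $L$ with values in $\rr i\oplus\cc j$ whose values on simplices of $\nu$ lie in $\rr i$. Let $C_0^n$ be the subspace vanishing on $\partial L$. Give these spaces the standard inner products. Each point of $Y$ defines a coboundary and a real valued cup product:
\begin{align*}
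dc(0\dots n)&=\Ad(A_{01})c(1\dots n)+\textstyle\sum_{s\ge1}(-1)^sc(0\dots\hat s\dots n),\\
(c\cup c')(0\dots n)&=\langle c(0\dots p),\Ad(A_{0p})c'(p\dots n)\rangle .
\end{align*}
On $C_0^2$ define $Q(c)=(c\cup c)[L]$. At a point of $\calr$ we have $d^2=0$, and the Leibniz rule holds. Indeed, each simplex lies either in $X$, where $A$ is flat, or in $\nu$, where $\Ad(A)$ acts trivially on the coefficients.

\begin{lemma}\label{duality}
At each point of $\calr$, the pairing $H^n(C_0)\times H^{4-n}(C)\to\rr$ given by $(c\cup c')[L]$ is perfect.
\end{lemma}

\begin{proof}
There are exact sequences
\begin{gather*}
0\to C^*(X,\partial X;\Ad A)\to C_0^*\to C^*(\nu,N;\rr)\to0,\\
0\to C^*(\nu,W;\rr)\to C^*\to C^*_W\to0,
\end{gather*}
where $C_W^*\subset C^*(X;\Ad A)$ consists of the cochains with values in $\rr i$ on $W$. On $W$ the connection is abelian, and its holonomy around a circle fiber is $e^{iu}$. So the quotient $C^*(W;\cc j)$ is acyclic, and $C_W^*$ computes $H^*(X;\Ad A)$.

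The two subcomplexes are orthogonal under the pairing. The pairings induced between each subcomplex and the quotient in the other row are the duality pairings of $(X,\partial X)$ and of $(\nu;N,W)$. The five lemma completes the proof.
\end{proof}

At a point of $\calr$, let $b^\pm$ be the positive and negative indices of $Q$ on $H^2(C_0)$, and put
$$n^\pm=\rank(d\co C_0^2\to C_0^3)+b^\pm.$$

\begin{lemma}\label{constant}
The function $n^+$ is locally constant on $\calr$.
\end{lemma}

\begin{proof}
By Lemma~\ref{forms}, $n^\pm$ is the maximum over $\kappa$ of the positive index of $\pm Q(c)+\kappa|dc|^2$. So both functions are lower semicontinuous. It suffices to show that their sum is constant.

Write $h_n$, $h_n^0$ and $h_n^\partial$ for the Betti numbers of $C$, $C_0$ and $C/C_0$. The numbers $h_n^\partial$ are constant on $\calr$, since the connection on $\partial L$ is $\theta$. Also $h^0_0=0$, so the rank in the definition of $n^\pm$ is a constant plus $h_1^0-h_2^0$. By Lemma~\ref{duality}, the radical of $Q$ is the kernel of $H^2(C_0)\to H^2(C)$. The long exact sequence shows that this kernel has dimension $h_0-h_0^\partial+h_1^0-h_1+h_1^\partial$. Thus, up to a constant,
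$$n^++n^-=h_1^0-h_2^0+h_1-h_0=h_1^0-h_2^0+h_3^0-h_4^0.$$
The last expression is minus the Euler characteristic of $C_0$, which is constant.
\end{proof}

\subsection{Curvature along an arc.}
The next lemma takes the place of the Chern-Weil formula.

\begin{lemma}\label{arc}
Let $(\zeta(t),A(t))$ be an analytic arc in $Y$ with initial point in $\calr$. Let $p$ be the order of vanishing of $\zeta(t)$, and let $\zeta_0$ be its leading coefficient if $p<\infty$. Let $m$ be the minimum of $2p$ and the order of vanishing of $F^\circ(t)$, and assume that $m<\infty$. Let $F_0$ be the coefficient of $t^m$ in $F^\circ(t)$. Then, at the initial point, $dF_0=0$ and
$$Q(F_0)=\begin{cases}0&\text{if }m<2p,\\ -q(\zeta_0)-kv(\zeta_0)^2&\text{if }m=2p.\end{cases}$$
\end{lemma}

\begin{proof}
Dots denote derivatives in $t$. If $p=\infty$, the terms below that involve $p$ are absent. By~\eqref{expand}, $F=O(t^{3p})$ on $\partial L$. Hence $F=t^mF_0+O(t^{m+1})$ on all of $L$. For every tetrahedron,
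$$H_{012}H_{023}=(A_{01}H_{123}A_{01}^{-1})H_{013}.$$
This gives $dF=O(t^{2m})$ on $X$ and $dF=0$ on $\nu$. In particular, $dF_0=0$.

Put $\xi=\dot AA^{-1}\in C^1$. Differentiating the definition of $F$ gives
$$d\xi=\dot F+i\dot U\,d\alpha+O(t^m).$$
The Leibniz rule for $\xi\cup F$ holds exactly on $\nu$. On $X$ it holds up to an error $O(t^{2m})$, because there $A_{01}A_{12}=A_{02}+O(t^m)$ and $F=O(t^m)$. Evaluating it on $[L]$, we obtain
\begin{equation}\label{stokes}
(\dot F\cup F)[L]+\dot U\,(i\,d\alpha\cup F)[L]=(\xi\cup F)[S^3]+O(t^{2m}).
\end{equation}
We compute the three terms. The first is $mt^{2m-1}Q(F_0)+O(t^{2m})$.

For the second, we claim that $(i\,d\alpha\cup F)[L]=v(\zeta(t))$. Both sides vanish at $t=0$. Only $[\nu]$ contributes to the left side, since $d\alpha=0$ on $X$. On $\nu$ write $\xi=i(\dot U\alpha+w)$. Then $\dot F=i\,dw$, and on $N$ the cochain $w$ is the cocycle obtained by integrating $\dot y$. Since $d\alpha$ vanishes on $W$, the derivative of the left side is
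$$(d\alpha\cup dw)[\nu]=(d\alpha\cup w)[N]=\int_{S^3}d\alpha\wedge\dot y=\int_{S^3}\alpha\wedge\dot\beta=\dot v.$$
This proves the claim. The second term is therefore $\frac k2\dot vv=kp\,v(\zeta_0)^2t^{4p-1}+O(t^{4p})$.

For the third, use~\eqref{expand},~\eqref{boundaryterm} and the multiplicativity of the de Rham isomorphism. They give
$$(\xi\cup F)[S^3]=-p\big(2q(\zeta_0)+kv(\zeta_0)^2\big)t^{4p-1}+O(t^{4p}).$$
Since $4p\ge2m$, equation~\eqref{stokes} becomes
$$mt^{2m-1}Q(F_0)=-2p\big(q(\zeta_0)+kv(\zeta_0)^2\big)t^{4p-1}+O(t^{2m}).$$
Compare the coefficients of $t^{2m-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{bound}.}
Let $\calr_0\subset\calr$ be the set on which $n^+=n^+(\theta)$. By Lemma~\ref{constant} it is open and closed in $\calr$. By Lemma~\ref{forms} and compactness, there is a single $\kappa$ for which
$$Q_\kappa(c)=Q(c)+\kappa|dc|^2$$
has positive index $n^+(\theta)$ at every point of $\calr_0$. Choose $\epsilon>0$ so that on $\calr_0$ all positive eigenvalues of $Q_\kappa$ exceed $2\epsilon$. On an invariant neighborhood of $\calr_0$, the eigenvectors with eigenvalue greater than $\epsilon$ span a smooth equivariant subbundle $\mathcal P\subset C_0^2$ of rank $n^+(\theta)$. Over that neighborhood consider the section
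$$s=(F^\circ\bmod\mathcal P,\ \varphi(\zeta))\quad\text{of the bundle}\quad\cale=(C_0^2/\mathcal P)\oplus\cc^r.$$

We claim that near $\calr_0$ the zero set of $s$ is exactly $\calr_0$. By~\eqref{positive}, any zero outside $\calr$ lies in the semianalytic set defined by
$$Q_\kappa(F^\circ)\ge\epsilon|F^\circ|^2,\qquad q(\zeta)+kv(\zeta)^2\ge\epsilon_0|\zeta|^4,\qquad (F^\circ,\zeta)\ne(0,0).$$
Suppose that the closure of this set meets $\calr_0$. By the curve selection lemma~\cite{loj}, there is an analytic arc that starts in $\calr_0$ and lies in the set for $t>0$. Apply Lemma~\ref{arc} to this arc. If $m=2p$, the second inequality gives $Q(F_0)<0$, and in particular $F_0\ne0$. If $m<2p$, then $F_0\ne0$ by definition and $Q(F_0)=0$. In both cases $F_0$ is a nonzero cocycle with $Q_\kappa(F_0)=Q(F_0)\le0$. This contradicts the first inequality, and the claim follows.

Choose a compact invariant neighborhood $\Omega$ of $\calr_0$ on which $s$ has no other zeros. Replace $\varphi$ by a smooth equivariant approximation, close enough that $s$ remains nonzero on the frontier of $\Omega$. Any equivariant map to $\cc^r$ vanishes at fixed points, so $\theta$ is still the only fixed zero in $\Omega$. We now check the remaining hypothesis of Lemma~\ref{circle} and compute $a-b$.

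At $\theta$ the complex $C_0^*$ splits, orthogonally for $Q_\kappa$, as
$$C^*(L,\partial L;\rr)\oplus C^*(X,\partial X;\cc_\omega).$$
The circle acts trivially on the first summand and by scalars on the second. The first summand has no cohomology in degrees $1$ and $2$. So $d$ maps its 1--cochains vanishing on $\Gamma$, which form the space $T^0$, isomorphically onto its 2--cocycles. The form $Q_\kappa$ vanishes on these cocycles. By the choice of $\kappa$, they are complementary to the invariant part of $\mathcal P$. Thus the derivative of $s$ maps $T^0$ isomorphically onto $\cale^0$.

For the second summand we use complex dimensions. Let $c_n$ and $\beta_n^0$ be the dimensions of its cochain and cohomology groups. Let $\beta^\pm$ be the indices of its Hermitian intersection form, and let $\beta_1=\dim H^1(X;\cc_\omega)$. In this summand the cocycles of degree two have dimension $\beta_2^0+c_1-c_0-\beta_1^0$. Therefore
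$$a=\eta+c_1-c_0,\qquad b=(\beta_2^0+c_1-c_0-\beta_1^0)-\beta^++r.$$
Since $\chi(X)=2g$, duality gives $\beta_2^0-\beta_1^0=2g+\beta_1$. The bundle $\cc_\omega$ is acyclic on $W$, so $H^0(\partial X;\cc_\omega)=0$ and $H^1(\partial X;\cc_\omega)$ has dimension $\eta$. The radical of the intersection form thus has dimension $\eta-\beta_1+\beta_1^0$, and
$$\beta^++\beta^-=2g+2\beta_1-\eta.$$
Finally, $\beta^+-\beta^-=\pm\sigma_\omega(K)$. This is the description of the Tristram-Levine signature as the twisted signature of a surface exterior, which holds for locally flat surfaces and for every $\omega\ne1$ on the unit circle~\cite[Section 3]{cnt}. Combining these equations, the unknown $\beta_1$ cancels:
$$a-b=\tfrac12\big(\eta\pm\sigma_\omega(K)\big)-g-r.$$
By Lemma~\ref{circle} this number is at most zero, which proves the theorem. \qed

\section{Slopes and the stable genus.}\label{secstable}

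We now apply Theorem~\ref{bound} to large connected sums.

\begin{theorem}\label{stable}
Let $J_1,\dots,J_s$ be knots whose Alexander polynomials have $\omega$ as a simple root. Suppose that they have the same value of $\sigma_\omega$ and the same sign of $v$. Put
$$a=a_\omega(J_1),\qquad a'=\max\{0,a_\omega(J_2),\dots,a_\omega(J_s)\},$$
and assume that $a>a'$. If $\sum c_i=0$, then
$$g_{st}\Big(\sum c_iJ_i\Big)\ge|c_1|\Big(1-\frac{a'}{a}\Big).$$
\end{theorem}

\begin{proof}
Let $J=\sum c_iJ_i$. We may assume that $c_1>0$. The knot $nJ$ has some number $N$ of summands of the form $J_i$, and the same number of the form $-J_i$. Hence $\sigma_\omega(nJ)=0$ and $\eta_\omega(nJ)=2N$. By Proposition~\ref{basic}, there are coordinates $(z,w)\in\cc^N\oplus\cc^N$ on $\calh(nJ)$ in which
$$v=\pm\Big(\sum|z_i|^2-\sum|w_i|^2\Big),\qquad q=\sum a_i|z_i|^4-\sum a_i'|w_i|^4.$$
Here the first $nc_1$ of the $a_i$ equal $a$, and every $a_i'$ is at most $a'$.

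Let $r=\lfloor nc_1a'/a\rfloor$, which is less than $N$, and take $\psi\co\cc^N\to\cc^r$ from Lemma~\ref{spread}. Define
$$\varphi(z,w)=(z_{nc_1+1},\dots,z_N,\psi(w)).$$
Suppose that $\varphi$ and $v$ vanish at a nonzero vector. Then $\sum|z_i|^2=\sum|w_i|^2$ has a common value $Z>0$. The Cauchy-Schwarz inequality and Lemma~\ref{spread} give
$$q\ge\frac{aZ^2}{nc_1}-\frac{a'Z^2}{r+1}>0.$$
Theorem~\ref{bound} now yields
$$g_4(nJ)\ge N-(N-nc_1+r)\ge nc_1(1-a'/a).$$
Divide by $n$.
\end{proof}

\begin{corollary}\label{invariance}
Suppose that $\omega$ is a simple root of both $\Delta_K$ and $\Delta_{K'}$. If $a_\omega(K)\ne a_\omega(K')$, then $g_{st}(K-K')>0$. In particular, the slope is a topological concordance invariant.
\end{corollary}

\begin{proof}
If $\sigma_\omega(K)\neq\sigma_\omega(K')$, the signature functions differ at points near $\omega$, and we are done. Assume that these values agree. If the signs of $v$ differ, then $v$ is definite on $\calh(nK-nK')$, and Theorem~\ref{bound} with $r=0$ gives $g_4(nK-nK')\ge n$. Otherwise Theorem~\ref{stable} applies, after exchanging the two knots or negating both if necessary.
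\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Take the knots $K_n$ of Section~\ref{secfamily}, with $\omega=e^{i\pi/3}$. They share their Alexander polynomial and signature function. By Theorem~\ref{family}, there is an $n_0$ such that $a_\omega(K_n)$ is positive and strictly increasing for $n\ge n_0$.

Let $J=\sum_{n\ge n_0}c_nK_n$ be a nontrivial combination. The common signature function jumps at $\omega$, so it is nonzero on one side of $\omega$. If $\sum c_n\ne0$, this gives $g_{st}(J)>0$. If $\sum c_n=0$, apply Theorem~\ref{stable} to the knots with $c_n\neq0$, taking $J_1$ to be the one of largest index. The statement about orientations follows from Corollary~\ref{invariance}, since the slope is unchanged by reversal.
\end{proof}

\noindent{\bf Note.} The slopes tend to infinity. So for fixed $m$ and any $\epsilon>0$, Theorem~\ref{stable} gives $g_{st}(K_n-K_m)\ge1-\epsilon$ for all large $n$.

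\subsection{A winding number one pattern.}
If $P$ has winding number one and takes the unknot to a slice knot, then $P(J)$ and $J$ have homology cobordant $0$--surgeries~\cite{cfhh}. In the smooth category they need not be concordant, as is shown in the same paper. The topological analog also holds.

\begin{theorem}\label{satthm}
There are a winding number one pattern $P$, taking the unknot to a ribbon knot, and a knot $J$ such that $P(J)$ is not topologically concordant to $J$.
\end{theorem}

\begin{proof}
Let $J$ be one of the $K_n$ with slope $a>0$, and let $R=J\cs-J$. Let $\mu$ be a meridian of $R$, and let $\lambda$ be the longitude of the first summand. Choose a curve $c$ in the exterior of $R$ that is homotopic there to $\mu\lambda$. By changing crossings of $c$ with itself, make it unknotted in $S^3$. Let $P$ be $R$, viewed in the exterior of $c$.

Represent a class $\zeta_1+\zeta_2\in\calh(R)$ as in the proof of Proposition~\ref{basic}(3). The forms vanish along $\mu$ and $\lambda$, so $h(\zeta_1+\zeta_2,c)=v(\zeta_1)$.

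The companion torus is acyclic, so $\calh(P(J))=\calh(R)\oplus\calh(J)$ and $v$ is additive. Represent $\zeta_R\in\calh(R)$ by a form vanishing near $c$, and write $h=h(\zeta_R,c)$. Up to exact forms, its primitive $y$ extends over the exterior of $J$ as $h$ times the linking form of $J$. In the same way, the primitive for $\zeta_J\in\calh(J)$ extends over the exterior of $c$ as $v(\zeta_J)\alpha_c$. Therefore
$$q(\zeta_R+\zeta_J)=q(\zeta_R)+q(\zeta_J)+2h\,v(\zeta_J).$$

The knot $P(J)-J$ has $\sigma_\omega=0$, since a winding number one satellite has the Seifert form of the corresponding connected sum. It also has $\eta_\omega=4$. Take coordinates $z_1,z_2$ for $R$, $z_3$ for the companion and $z_4$ for $-J$, normalized so that with $s_i=|z_i|^2$,
$$v=\pm(s_1-s_2+s_3-s_4),\qquad q=a(s_1^2-s_2^2+s_3^2-s_4^2)+2s_1s_3.$$
Let $\varphi=z_2-z_4$. Where $\varphi=v=0$ we have $s_2=s_4=\frac12(s_1+s_3)$, and so $q=\frac a2(s_1-s_3)^2+2s_1s_3$. This is positive except at the origin. Theorem~\ref{bound} gives $g_4(P(J)-J)\ge1$.
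\end{proof}

\section{Questions.}

\begin{enumerate}
\item What is $g_{st}(K_n-K_m)$? The lower bound of Theorem~\ref{stable} is less than $1$ when both slopes are positive. Is it ever sharp?\vskip.1in

\item Can two knots with the same $0$--surgery have different topological 4--genera? Can their cobordism distance be arbitrarily large?\vskip.1in

\item Does Theorem~\ref{satthm} hold for a pattern that takes the unknot to the unknot, such as the Mazur pattern? Our proof uses the Alexander module of $R$ and says nothing in that case.\vskip.1in

\item Is there a counterexample to the topological Akbulut-Kirby conjecture whose Alexander polynomial has no roots on the unit circle?\vskip.1in

\item How deep do the knots $K_n-K_m$ lie in the solvable filtration of Cochran, Orr and Teichner~\cite{cot}?
\end{enumerate}

\appendix

\section{Circle actions}

\begin{proof}[Proof of Lemma~\ref{circle}]
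Suppose that $a>b$. By equivariance, the derivative of $s$ at $x$ is the sum of the given isomorphism $T^0\to\cale^0$ and a complex linear map $\cc^a\to\cc^b$. In equivariant coordinates near $x$, add to $s$ a small complex linear map $\cc^a\to\cc^b$, multiplied by an invariant cutoff function, so that the derivative becomes surjective. This does not change $s$ on the fixed set.

Now $s$ is transverse to zero near $x$. Its remaining zeros in $\Omega$ form a compact set on which the action is free. By ordinary transversality in the quotient, a small equivariant perturbation supported near that set makes $s$ transverse to zero throughout $\Omega$. The zero set $Z$ is then a closed manifold of dimension $2e$, where $e=a-b>0$. The circle acts freely on $Z-\{x\}$, and near $x$ it acts as on $\cc^e$.

Remove an invariant open ball about $x$ from $Z$ and divide by the circle. The result is a compact manifold with boundary $\cc P^{e-1}$, over which the Hopf bundle extends. This is impossible, since the $(e-1)$--st power of the mod $2$ Euler class of the Hopf bundle is nonzero on the fundamental class of $\cc P^{e-1}$.
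\end{proof}

\end{document}
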